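# Wave operators on $\mathbb Z^d$, $d\ge2$, are bounded on $\ell^p$ only for $p=2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Under standard assumptions, the wave operators of $-\Delta+V$ are bounded on $L^p(\mathbb R^d)$ and on $\ell^p(\mathbb Z)$ for $1<p<\infty$. We settle the corresponding problem on $\mathbb Z^d$, $d\ge2$, in the negative. For every nonzero real potential $V=O(|x|^{-d-\varepsilon})$ and every $p\ne2$, the wave operators are unbounded on $\ell^p$. No spectral assumption is needed. The proof builds Besicovitch sets out of wave fronts, using a quantity that also appears in the rank-one Hessian formula with which Cuenin and Ikromov located lattice caustics. We also show that the $\ell^1\to\ell^\infty$ dispersive estimate nevertheless holds at the free rate for $d\ge3$.

## 1. Introduction

Let $H_0=-\Delta$ on $\ell^2(\mathbb Z^d)$. This is the Fourier multiplier $h(D)$ with $h(\xi)=\sum_j(2-2\cos\xi_j)$. Let $H=H_0+V$, where $V$ is real and
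$$|V(x)|\le C\langle x\rangle^{-\rho},\qquad \rho>1. \tag{1}$$
The wave operators $W_\pm=\operatorname{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_0}$ are isometries into the absolutely continuous subspace $\mathcal H_{ac}$ of $H$. The scattering operator is $S=W_+^*W_-$. If $W_\pm$ are bounded on $\ell^p$ spaces, estimates for functions of $H_0$ transfer to $H$. The problem is to decide for which $p$ they are bounded.

### Previous results

On $\mathbb R^d$, with suitable decay and regularity and with zero a regular energy, Yajima proved boundedness for $1\le p\le\infty$ if $d\ge3$, and for $1<p<\infty$ if $d=2$ [Y1, Y2]. Weder [W] treated $d=1$, and Erdoğan and Green [EG] treated $(-\Delta)^m$ for $d>2m$. Known failures come from endpoint exponents [HY], threshold singularities [Y3], rough potentials [EGG] or long-range potentials [M].

On $\mathbb Z$, boundedness for $1<p<\infty$ is due to Cuccagna [C] for $-\Delta+V$, and to Huang and Yao [HY] for $\Delta^2+V$. Huang and Yao describe the lattice problem as largely unexplored and name [C] as the only earlier result.

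For $\mathbb Z^d$ with $d\ge2$, I know of no previous result for any $p\neq2$. The closest results are threshold expansions and weighted $\ell^2$ decay, due to Komech, Kopylova and Vainberg [KKV] for $d=2$, and to Kopylova [Ko] and Chen, Huang and Yao [CHY] for $d=3$.

### New results

Call a bounded operator $T$ on $\ell^2$ an *intertwiner* if $e^{-itH}T=Te^{-itH_0}$ for all $t$. Both $W_\pm$ are intertwiners. Put $\alpha=|1/p-1/2|$ and
$$N_p(T,R)=\sup|\langle Tf,g\rangle|,$$
where the supremum is over bounded $f,g$ supported in $\{|x|\le R\}$ with $\|f\|_p,\|g\|_{p'}\le1$.

**Theorem A.** *Let $d\ge2$, and let $V\not\equiv0$ satisfy (1) with $\rho>d$. Let $1\le p\le\infty$ and $p\ne2$. Then none of $W_\pm,W_\pm^*$ is bounded on $\ell^p(\mathbb Z^d)$.*

*More precisely, let $T$ be $W_+$, $W_-$, or any intertwiner whose range is dense in $\mathcal H_{ac}$. There are $c,\gamma>0$ such that for all large $R$,*
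$$N_p(T,R)\ge c(\log R)^{\alpha}\qquad\text{and}\qquad N_p(T,R)\ge cR^{\gamma(\alpha-1/4)}. \tag{2}$$
*If only $\rho>1$, the same holds for $H_0+gV$ for all sufficiently small real $g\neq0$.*

The second bound in (2) gives power growth when $p<4/3$ or $p>4$.

Theorem A follows from a general obstruction. Let $X=\mathbb Z^d$ or $\mathbb R^d$. Let $h$ be a real-valued analytic function on $\mathbb T^d$ or $\mathbb R^d$ respectively, and put $H_0=h(D)$. The definitions above carry over. Where the Hessian $h''$ is invertible, set
$$\kappa=\nabla h\cdot(h'')^{-1}\nabla h .$$
Let $\Omega$ be the open set on which $h''$ is invertible and $\nabla h,\nabla\kappa$ are linearly independent.

**Theorem B.** *Suppose that $\Omega\ne\emptyset$ and that $V$ satisfies (1). Every intertwiner $T$ with $W_+^*T\ne W_-^*T$ satisfies (2) for $1\le p\le\infty$. In particular, if $W_+$ or $W_-$ is bounded on $L^p(X)$ for one $p\ne2$, then $S=I$.*

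Theorem B applies to $T=W_-\chi(H_0)$, with $\chi$ bounded, whenever $(S-I)\chi(H_0)\ne0$. So the failure persists after cutting off the thresholds.

The principal application of $L^p$ bounds does survive. For $V\in\ell^1(\mathbb Z^d)$ let $\mathcal D(z)=\det(I+V(H_0-z)^{-1})$. For $d\ge3$ this function extends continuously to $\operatorname{Im}z\ge0$ (see §4).

**Theorem C.** *Let $H_0=-\Delta$ on $\mathbb Z^d$ with $d\ge3$, and let $V\in\ell^1$ be real. Suppose that $\mathcal D(\lambda+i0)\ne0$ for all $\lambda\in[0,4d]$. Then*
$$\|e^{-itH}P_{ac}\|_{\ell^1\to\ell^\infty}\le C\langle t\rangle^{-d/3}.$$

The hypothesis excludes eigenvalues and resonances in $[0,4d]$, and it holds when $\|V\|_1$ is small. The rate is the sharp free rate of [SK].

For $1<\rho\le d$ and large coupling, I do not exclude nonzero potentials with $S=I$. Theorem B says nothing about such potentials.

### The idea

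The function $\kappa$ also appears in the work of Cuenin and Ikromov [CI], who replace the lattice Klein–Gordon phase by a separable function minus the square of an affine function. Its Hessian is a rank-one perturbation of a diagonal matrix, so they can compute the determinant and locate the caustics. Their formula is, up to a nonzero factor, the case $F(E)=\sqrt{1+E}$ of
$$\det(F\circ h)''=F'(h)^{d-1}\big(F'(h)+F''(h)\kappa\big)\det h''.$$
Thus, on each level set of $h$, the wave $e^{-itF(H_0)}\phi$ focuses where $\kappa=-F'/F''$.

By choosing the time of flight as a function of energy, we can focus on any level set of $\kappa$. Focusing on different level sets at different scales produces a Besicovitch set. Scattering commutes with these time delays, but it moves mass between different values of $\kappa$. Fefferman's argument for the ball multiplier [F] then applies.

For $h=|\xi|^2$ we have $\kappa=2h$, so $\Omega$ is empty and there is no obstruction. For the lattice Laplacian,
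$$\kappa=2\sum_j\frac{\sin^2\xi_j}{\cos\xi_j},\qquad \partial_j\kappa=(1+\sec^2\xi_j)\,\partial_jh. \tag{3}$$
Hence $\Omega\ne\emptyset$ for $d\ge2$. It contains every point at which all $\cos\xi_j\ne0$, $\sin\xi_1\sin\xi_2\ne0$ and $\cos^2\xi_1\ne\cos^2\xi_2$.

## 2. Four lemmas

In §§2–3 we work in the setting of Theorem B, with the unitary Fourier transform. The complement of $\Omega$ has measure zero, because it is the zero set of the nonzero analytic function $(\det h'')^5|\nabla h\wedge\nabla\kappa|^2$.

A *patch* is an open ball $U$ with $\overline U\subset\Omega$ such that $\nabla h$ is a diffeomorphism on a neighbourhood of $\overline U$. We denote its inverse by $\eta$. A *packet on $U$* is a function $\phi$ with $\hat\phi\in C_c^\infty(U)$. Packets span a dense subspace of $L^2(X)$.

Write $[\phi]=\|\hat\phi\|_{C^M}$, where $M=M(d,\rho)$ is a large fixed integer. Constants may depend on the patch and on a fixed compact subset containing $\operatorname{supp}\hat\phi$.

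Differentiating $\nabla h(\eta(x/s))=x/s$ gives the form in which we use $\kappa$:
$$\partial_s\,h(\eta(x/s))=-s^{-1}\kappa(\eta(x/s)). \tag{4}$$

**Lemma 1.** *For a packet $\phi$ and $s,r\in\mathbb R$,*
$$\|Ve^{-isH_0}e^{ir\kappa(D)}\phi\|_2\le C[\phi](1+|s|+|r|)^{-\rho}. \tag{5}$$
*Consequently $W_\pm$ exist, and*
$$\|(W_+-e^{isH}e^{-isH_0})\phi\|_2\le C[\phi]s^{1-\rho}\qquad(s\ge1), \tag{6}$$
$$\|(W_\pm-I)e^{ir\kappa(D)}\phi\|_2\to0\qquad(r\to\infty). \tag{7}$$

*Proof.* We may assume $L=|s|+|r|\ge1$. By linear independence and compactness, $|s\nabla h-r\nabla\kappa|\ge2cL$ on the patch.

For $|x|\le cL$, the phase $x\cdot\xi-sh+r\kappa$ therefore has gradient at least $cL$, and its derivatives are $O(L)$. Integration by parts bounds the wave there by $C[\phi]L^{-M}$. For $|x|>cL$, use $|V|\le CL^{-\rho}$ and unitarity. This proves (5).

Now integrate $\frac{d}{ds}e^{isH}e^{-isH_0}=ie^{isH}Ve^{-isH_0}$ to obtain the remaining statements. ∎

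For $r=0$, this proof needs only $\nabla h\ne0$ on $\operatorname{supp}\hat\phi$.

**Lemma 2.** *For a packet $\phi$ on $U$ and $s\ge1$, there is a function $E_s\phi$, vanishing unless $x/s\in\nabla h(U)$, such that*
$$|E_s\phi(x)|\le Cs^{-d/2}|\hat\phi(\eta(x/s))|,\qquad \|e^{-isH_0}\phi-E_s\phi\|_2\le C[\phi]s^{-1}.$$

*Proof.* Take the leading term of stationary phase,
$$E_s\phi(x)=s^{-d/2}\,\frac{e^{i(x\cdot\xi-sh(\xi))-i\pi\operatorname{sgn}h''(\xi)/4}}{|\det h''(\xi)|^{1/2}}\,\hat\phi(\xi),\qquad \xi=\eta(x/s).$$
By stationary and nonstationary phase [H, §7.7], the remainder is $O([\phi]s^{-d/2-1}\langle x/s\rangle^{-d})$. Its $L^2(X)$ norm is $O([\phi]s^{-1})$. ∎

For an intertwiner $T$, put $B_\pm=W_\pm^*T$. These operators commute with $e^{-itH_0}$, and hence with all bounded Borel functions of $H_0$. The next lemma says that they cannot both conserve $\kappa$ unless they are equal.

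**Lemma 3.** *Suppose $B_+\ne B_-$. Then there are packets $\phi$ on $U$ and $\psi$ on $U'$ such that $\langle B_\pm\phi,\psi\rangle\ne0$ for at least one sign, and the intervals $\kappa(U),\kappa(U')$ satisfy*
$$\operatorname{dist}(\kappa(U),\kappa(U'))\ge4\max(|\kappa(U)|,|\kappa(U')|). \tag{8}$$

*Proof.* Suppose not. Fix $c\in\mathbb R$, and let $\hat f,\hat g\in C_c^\infty(\Omega)$ be supported on opposite sides of $\{\kappa=c\}$. A fine partition of unity splits $f$ and $g$ into packets such that every pair satisfies (8). Hence $\langle B_\pm f,g\rangle=0$.

The set $\{\kappa=c\}$ is null, because $\nabla\kappa\ne0$ on $\Omega$. By density, $B_\pm$ commute with $1_{\{\kappa<c\}}(D)$ for every $c$. They therefore commute with $e^{ir\kappa(D)}$. For any $f\in L^2$ and any packet $\psi$, (7) now gives
$$\langle(B_+-B_-)f,\psi\rangle=\langle Te^{ir\kappa(D)}f,\,(W_+-W_-)e^{ir\kappa(D)}\psi\rangle\to0 .$$
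So $B_+=B_-$, a contradiction. ∎

Let $\delta=2^{-n}$. Given $1/\delta$ affine functions $\ell_j:\mathbb R\to\mathbb R$, put
$$\mathcal N(u,w)=\#\{j:0<w-\ell_j(u)<\delta\}.$$
Then $\int\mathcal N(u,w)\,dw=1$ for every $u$. The following is a standard Besicovitch construction; compare [Ke].

**Lemma 4.** *There are such functions $\ell_j$, with coefficients in $[-1,1]$, for which*

1. *$\mathcal N(u,w)\le1$ when $u\ge2$;*
2. *$|\{w:\mathcal N(u,w)>0\}|\le4/n$ when $0\le u\le1/2$.*

*Proof.* Index the functions by $e\in\{0,1\}^n$, and set
$$\ell_e(u)=\sum_{k=1}^ne_k2^{-k}(u-k/n).$$
If $u\ge2$ and $e,e'$ first differ in position $m$, then
$$|\ell_e(u)-\ell_{e'}(u)|\ge(u-m/n)\Big(2^{-m}-\sum_{m<k\le n}2^{-k}\Big)\ge\delta .$$
This proves the first claim.

For $0\le u\le1/2$, put $m=\lfloor nu\rfloor$. Once $e_1,\dots,e_m$ are fixed, $\ell_e(u)$ lies in an interval of length at most $\sum_{k>m}2^{-k}(k-m)/n\le2^{1-m}/n$. The measure in the second claim is therefore at most
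$$2^m(2^{1-m}/n+2^{-n})\le2/n+2^{-n/2}\le4/n. \qquad\blacksquare$$

## 3. Proof of Theorem B

Take $\phi,\psi$ from Lemma 3. Replacing $(h,V)$ by $(-h,-V)$ interchanges $W_+$ and $W_-$ and changes $\kappa$ to $-\kappa$. So we may assume $\langle B_+\phi,\psi\rangle\ne0$.

We first treat $p\ge2$. Put $q=p'$, so that $1/q-1/2=\alpha$. By (8), there is a function $u=c_1\kappa+c_0$, with $c_1\ne0$, such that
$$u\ge2\ \text{ on }U,\qquad 0\le u\le1/2\ \text{ on }U'. \tag{9}$$

Let $t$ be large. Put $\beta=\min(1,\rho-1)$ and
$$n=\Big\lfloor\frac{\beta\log_2t}{3M+5}\Big\rfloor,\qquad\delta=2^{-n}. \tag{10}$$
All constants below are independent of $t$.

Let $\ell_j$ be any $1/\delta$ affine functions with coefficients in $[-1,1]$. Write $\ell_j(u(\xi))=a_j\kappa(\xi)+b_j$, where $|a_j|+|b_j|\le C$. Fix a real $k\in C_c^\infty((1/4,3/4))$ with $\int k^2=1$. For $\lambda\in\mathbb R$ define
$$k_{j,\lambda}(E)=k\Big(\frac{E-\lambda}{\delta^3}-\frac{b_j}{\delta}\Big),\qquad s_j=t(1+\delta^2a_j),\qquad d\mu(\lambda)=\delta^{-2}d\lambda .$$
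For every $E$,
$$\sum_j\int k_{j,\lambda}(E)^2\,d\mu(\lambda)=1. \tag{11}$$

The test functions are
$$f_{j,\lambda}=E_{s_j}\big(k_{j,\lambda}(H_0)\phi\big),\qquad g_{j,\lambda}=E_{s_j}\big(k_{j,\lambda}(H_0)\psi\big).$$
They are $O(t^{-d/2})$ pointwise and are supported in $|x|\le R:=C_0t$. They vanish unless $\lambda$ lies in a fixed bounded interval.

**Step 1: the pairing.** The packets $\phi'=k_{j,\lambda}(H_0)\phi$ and $\psi'=k_{j,\lambda}(H_0)\psi$ have bounded $L^2$ norms and satisfy $[\phi']+[\psi']\le C\delta^{-3M}$. By intertwining,
$$\langle Te^{-isH_0}\phi',e^{-isH_0}\psi'\rangle=\langle T\phi',e^{isH}e^{-isH_0}\psi'\rangle .$$
Apply Lemma 2 and (6) with $s=s_j$. Since $B_+$ commutes with $k_{j,\lambda}(H_0)$, we get
$$\langle Tf_{j,\lambda},g_{j,\lambda}\rangle=\langle k_{j,\lambda}(H_0)^2B_+\phi,\psi\rangle+O(\delta^{-3M}t^{-\beta}).$$
Summing in $j$ and integrating over the bounded $\lambda$-interval multiplies the error by $O(\delta^{-3})$. By (10) and (11),
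$$\int\sum_j\langle Tf_{j,\lambda},g_{j,\lambda}\rangle\,d\mu=\langle B_+\phi,\psi\rangle+O(\delta^2).$$

Put $F=(\sum_j|f_{j,\lambda}(x)|^2)^{1/2}$ and $G=(\sum_j|g_{j,\lambda}(x)|^2)^{1/2}$. By the Marcinkiewicz–Zygmund inequality, a bounded operator on $L^q$, $1\le q\le2$, acts on $L^q(\ell^2)$ with comparable norm. Apply this to $1_{|x|\le R}T^*1_{|x|\le R}$, and then use Hölder's inequality. The result is
$$|\langle B_+\phi,\psi\rangle|\le C\,N_p(T,R)\,\|F\|_{L^p(dx\,d\mu)}\|G\|_{L^q(dx\,d\mu)}+C\delta^2. \tag{12}$$

**Step 2: the wave fronts are strips.** Suppose $f_{j,\lambda}(x)\ne0$. Then $x/s_j\in\nabla h(\operatorname{supp}\hat\phi)$. For small $\delta$, the segment from $x/s_j$ to $x/t$ therefore lies in $\nabla h(U)$. Put
$$\xi=\eta(x/t),\qquad w=\delta^{-2}(h(\xi)-\lambda).$$
By (4) and Taylor's formula,
$$h(\eta(x/s_j))=h(\xi)-\delta^2a_j\kappa(\xi)+O(\delta^4).$$
So the argument of $k$ in $k_{j,\lambda}(h(\eta(x/s_j)))$ equals
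$$\delta^{-1}\big(w-\ell_j(u(\xi))\big)+O(\delta).$$
This must lie in $(1/4,3/4)$. Hence $0<w-\ell_j(u(\xi))<\delta$ for small $\delta$. It follows that
$$F(x,\lambda)\le Ct^{-d/2}\,1_{\nabla h(U)}(x/t)\,\mathcal N(u(\xi),w)^{1/2}. \tag{13}$$
The same bound holds for $G$, with $U'$ in place of $U$. For fixed $x$, the measure $d\mu$ becomes $dw$. The relevant points $x$ form a set of measure $O(t^d)$ in $X$.

**Step 3: the logarithmic bound.** Choose the $\ell_j$ from Lemma 4. For $u\ge2$, $\mathcal N(u,\cdot)$ is the indicator of a set of measure one. By (9) and (13),
$$\|F\|_p\le Ct^{d/p-d/2}. \tag{14}$$
For $0\le u\le1/2$, Hölder's inequality gives $\int\mathcal N^{q/2}dw\le(4/n)^{1-q/2}$. Hence
$$\|G\|_q\le Ct^{d/q-d/2}n^{-\alpha}.$$
The powers of $t$ cancel in (12), whose left side is a fixed positive number. Thus $N_p(T,R)\ge cn^\alpha\ge c'(\log R)^\alpha$.

**Step 4: the power bound.** Take $\chi\in C_c^\infty((-1,1))$ with $\sum_{m\in\mathbb Z}\chi(\cdot-m)=1$. Split $\psi$ into the packets
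$$\psi_m=\chi(u(D)/\delta-m)\psi,\qquad 0\le m\le1/(2\delta).$$
For some $m$ we have $|\langle B_+\phi,\psi_m\rangle|\ge c\delta$. Put $u_0=m\delta$ and
$$\ell_j(u)=j\delta(u-u_0),\qquad1\le j\le1/\delta .$$
Steps 1 and 2 apply to $\psi_m$ with uniform constants, since $\hat\psi_m$ is uniformly bounded and $[k_{j,\lambda}(H_0)\psi_m]\le C\delta^{-3M}$. Again $\mathcal N\le1$ for $u\ge2$, so (14) holds.

Now $G(x,\lambda)\ne0$ forces $|u(\xi)-u_0|\le2\delta$. Since $\nabla u\ne0$, such points $x$ form a set of measure $O(\delta t^d)$. This also holds for counting measure: as $t\ge1/\delta$, moving $x$ within a unit cube changes $u(\xi)$ by $O(\delta)$.

For these $x$, the function $\mathcal N(u(\xi),\cdot)$ is supported in $|w|\le3\delta$. Hence $\int\mathcal N^{q/2}dw\le C\delta^{1-q/2}$, and
$$\|G\|_q\le Ct^{d/q-d/2}\delta^{1/2+2\alpha}.$$
Inequality (12) becomes $c\delta\le CN_p(T,R)\delta^{1/2+2\alpha}+C\delta^2$. Therefore $N_p(T,R)\ge c\delta^{-2(\alpha-1/4)}$. This is the second bound in (2), with $\gamma=2\beta/(3M+5)$.

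**Step 5: the remaining assertions.** For $p<2$, take $q=p$ and interchange $U$ and $U'$ in (9). Apply Marcinkiewicz–Zygmund to $T$ instead of $T^*$, and split $\phi$ instead of $\psi$ in Step 4. The same estimates then hold with $F$ and $G$ interchanged.

Finally, for $T=W_+$ or $T=W_-$, the condition $W_+^*T\ne W_-^*T$ is exactly $S\ne I$. ∎

## 4. Proof of Theorem A

Since $W_\pm$ are isometries, $S=I$ if and only if $W_+=W_-$. If $T$ has dense range in $\mathcal H_{ac}$, then $W_+^*T=W_-^*T$ also forces $W_+=W_-$. Moreover $N_p(T^*,R)=N_{p'}(T,R)$. By (3) and Theorem B, it remains to prove that $W_+\ne W_-$.

For finitely supported $V$ this follows from the inverse scattering theorem of Isozaki and Korotyaev [IK]. We give direct proofs under our hypotheses.

### 4.1 Free estimates

For $\operatorname{Im}z>0$, the convolution kernels of $e^{-isH_0}$ and $(H_0-z)^{-1}$ are
$$A_x(s)=(2\pi)^{-d}\int_{\mathbb T^d}e^{i(x\cdot\xi-sh(\xi))}d\xi,\qquad G_x(z)=i\int_0^\infty e^{isz}A_x(s)\,ds .$$
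Separation of variables gives $|A_x(s)|=\prod_j|J_{x_j}(2s)|$. We use the classical Bessel bounds $|J_m|\le1$ and
$$|J_m(r)|\le Cr^{-1/4}\big(r^{1/3}+\big|r-|m|\big|\big)^{-1/4}\qquad(r\ge1,\ m\in\mathbb Z).$$
These bounds and Hölder's inequality, applied to two or three factors, give uniformly in $x$ and $L\ge1$
$$|A_x(s)|\le C\langle s\rangle^{-d/3},\qquad \int_L^{2L}|A_x(s)|\,ds\le\begin{cases}C,&d=2,\\ CL^{-1/2},&d\ge3.\end{cases} \tag{15}$$

### 4.2 Boundary values of the determinant

Let $\rho>d$, and put $v=|V|^{1/2}$ and $v'=v\operatorname{sgn}V$. Let $K(z)$ have kernel $v'(x)G_{x-y}(z)v(y)$. Then
$$\mathcal D(z)={\det}_2(I+K(z))\,\exp\Big(G_0(z)\sum_xV(x)\Big). \tag{16}$$
The regularized determinant $\det_2$ is continuous in the Hilbert–Schmidt norm and is bounded on bounded sets.

*Suppose $d\ge3$.* By (15), $\sup_x\|A_x\|_{L^1}<\infty$. By dominated convergence, $K$ extends to a bounded continuous Hilbert–Schmidt-valued function on $\operatorname{Im}z\ge0$. So $\mathcal D$ is bounded and continuous there. This uses only $V\in\ell^1$.

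*Suppose $d=2$.* Apply stationary phase with amplitude $e^{ix\cdot\xi}$ at the four nondegenerate critical points $\nu\in\{0,\pi\}^2$ of $h$. This gives
$$A_x(s)=1_{s\ge1}\,s^{-1}\sum_\nu c_\nu e^{i(\nu\cdot x-sh(\nu))}+\tilde A_x(s),$$
where $|\tilde A_x(s)|\le C\langle x\rangle^Ms^{-2}$ for $s\ge1$. Use this bound for $s\ge(2+|x|)^M$, and use (15) for smaller $s$. We obtain $\|\tilde A_x\|_{L^1(0,\infty)}\le C\log(2+|x|)$.

Accordingly,
$$K(z)=\tilde K(z)+\sum_\nu L_\nu(z)P_\nu,\qquad L_\nu(z)=ic_\nu\int_1^\infty e^{is(z-h(\nu))}\frac{ds}s,$$
where $P_\nu$ is the rank-one operator with kernel $v'(x)e^{i\nu\cdot(x-y)}v(y)$. Since $\sum|V(x)|\log^2(2+|x|)<\infty$, the operator $\tilde K$ extends boundedly and continuously to $\operatorname{Im}z\ge0$ in Hilbert–Schmidt norm. Its trace also extends boundedly and continuously.

As in (16), the function
$$\det\Big(I+\tilde K(z)+\sum_\nu\zeta_\nu P_\nu\Big)$$
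is therefore bounded and continuous on $\operatorname{Im}z\ge0$ for each $\zeta\in\{0,1\}^4$. It is affine in each $\zeta_\nu$, so its coefficients as a polynomial in $\zeta$ are bounded and continuous too.

Each $L_\nu$ is continuous on $\operatorname{Im}z\ge0$ away from $h(\nu)$, and is $O(\log(2+|z-h(\nu)|^{-1}))$. Hence $\mathcal D$ extends continuously to $\{\operatorname{Im}z\ge0\}\setminus\{0,4,8\}$. At these three points it grows at most like a power of a logarithm.

### 4.3 The case $\rho>d$

Suppose $S=I$. Since $V$ is trace class, the Birman–Krein formula [Yaf, Ch. 8] states that the scattering matrix satisfies
$$\det S(\lambda)=\overline{\mathcal D(\lambda+i0)}\big/\mathcal D(\lambda+i0)\qquad\text{for a.e. }\lambda\in[0,4d].$$
So the boundary values of $\mathcal D$ are real on $[0,4d]$. They are also real outside this interval.

By §4.2 and Schwarz reflection, $\mathcal D$ is holomorphic on $\mathbb C$, except possibly at $0,4,8$ when $d=2$. The growth bound makes those singularities removable. Since $\mathcal D\to1$ at infinity, Liouville's theorem gives $\mathcal D\equiv1$.

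For large $|z|$,
$$\log\mathcal D(z)=-\sum_{m\ge1}\frac{\operatorname{tr}(H^m-H_0^m)}{mz^m}.$$
The first two coefficients give $\sum V=0$ and $\sum V^2+4d\sum V=0$. Hence $V\equiv0$, a contradiction.

### 4.4 The case $\rho>1$ with small coupling

Let $H=H_0+gV$. Let $\hat\phi,\hat\psi$ be smooth and compactly supported in $\{\nabla h\ne0\}$. Duhamel's formula and (5) with $r=0$ give $\sup_s\|(e^{-isH}-e^{-isH_0})\psi\|_2=O(|g|)$. Therefore
$$\langle(W_+-W_-)\phi,\psi\rangle=ig\,\mathcal I(\phi,\psi)+O(g^2),\qquad \mathcal I(\phi,\psi)=\int_{\mathbb R}\langle Ve^{-isH_0}\phi,e^{-isH_0}\psi\rangle\,ds .$$
It suffices to find one pair with $\mathcal I\ne0$. Suppose there is none.

Fix $y_0\in\mathbb T^d\setminus\{0\}$, and choose $\xi_0$ with $2\xi_0=y_0$. Then $\nabla h(\xi_0)\ne0$. Let $\hat\phi$ and $\hat\psi$ be narrow nonnegative bumps, positive at $\xi_0$ and $-\xi_0$ respectively. With $\delta_0$ the Dirac measure, put
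$$m(y)=\int\hat\phi(\xi+y)\hat\psi(\xi)\,\delta_0\big(h(\xi+y)-h(\xi)\big)\,d\xi .$$
On the support of the integrand, the $\xi$-gradient of $h(\xi+y)-h(\xi)$ is close to $2\nabla h(\xi_0)\ne0$. So $m$ is smooth. Also $m(y_0)>0$, because $h$ is even. Fourier inversion gives
$$\mathcal I(\phi,\psi)=(2\pi)^{1-d}\sum_xV(x)\int e^{ix\cdot y}m(y)\,dy .$$

Translating both $\phi$ and $\psi$ by $a\in\mathbb Z^d$ multiplies $m$ by $e^{-ia\cdot y}$. Since $\mathcal I$ vanishes for every $a$, the distribution $m(y)\hat V(-y)$ is zero. Thus $\hat V$ vanishes near $-y_0$.

It follows that $\operatorname{supp}\hat V\subset\{0\}$. So $V$ is a polynomial tending to zero at infinity, and $V\equiv0$. This contradiction completes the proof of Theorem A. ∎

**A Euclidean consequence.** Take $h=|\xi|^4+\xi_1^2$ on $\mathbb R^d$, $d\ge2$. The surface $\{h=2\}$ is connected, and $h''$ is positive definite on it. On this surface $\kappa(e_1)=18/7$, while $\kappa(2^{1/4}e_2)=8/3$. Hence $\Omega\ne\emptyset$.

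The argument of §4.4 applies with integrals in place of sums. So for any nonzero $V$ satisfying (1) and all small $g\ne0$, the wave operators of $\Delta^2-\partial_1^2+gV$ are unbounded on $L^p(\mathbb R^d)$ for every $p\ne2$.

## 5. Proof of Theorem C

We use a Wiener algebra, in the spirit of [BG] and [EKT]. Put $\omega(s)=\langle s\rangle^{d/3}$. Let $\mathcal B$ consist of the functions $F(\lambda)=\int e^{is\lambda}f(s)\,ds$ with
$$\|F\|_{\mathcal B}=\|f\|_1+\|\omega f\|_\infty<\infty .$$
By (15), the functions $G_x(\cdot+i0)$ are bounded in $\mathcal B$ uniformly in $x$.

**Inversion in $\mathcal B$.** Since $\omega(s+s')\le C(\omega(s)+\omega(s'))$,
$$\|F_1F_2\|_{\mathcal B}\le C\big(\|f_1\|_1\|F_2\|_{\mathcal B}+\|F_1\|_{\mathcal B}\|f_2\|_1\big).$$
So $\mathcal B$ is a Banach algebra under an equivalent norm. Following Brandenburg [B], take $F_1=F_2=F^m$ and let $m\to\infty$. This shows that the spectral radius of $F$ is at most $\|f\|_1$.

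Every character of $\mathcal B$ therefore extends to $L^1(\mathbb R)$, and so is evaluation at some $\lambda$. Hence any element of $1+\mathcal B$ without real zeros is invertible.

Now let $F\in1+\mathcal B$ have no zeros on the support of some $\chi\in C_c^\infty(\mathbb R)$. Choose $0\le\theta\in C_c^\infty(\mathbb R)$ that is positive on the compact zero set of $F$ and vanishes on $\operatorname{supp}\chi$. Then
$$\chi/F=\chi\overline F/(|F|^2+\theta)\in\mathcal B. \tag{17}$$

**The resolvent.** Write $V=V_1+V_2$, where $V_1$ has finite support $Z$ and $\|V_2\|_1$ is small. The kernel of $(H_0+V_2-z)^{-1}$ is the Born series
$$Q(x,y)=G_{x-y}+\sum_{m\ge1}(-1)^m\sum_{x_1,\dots,x_m}G_{x-x_1}V_2(x_1)G_{x_1-x_2}\cdots V_2(x_m)G_{x_m-y}.$$
This series converges uniformly on $\operatorname{Im}z\ge0$. It equals the resolvent kernel for large $\operatorname{Im}z$, and hence for all $\operatorname{Im}z>0$ by analyticity. Its boundary values converge in $\mathcal B$, with bounds uniform in $x,y$.

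Let $\mathcal M=I+(V_1(a)Q(a,b))_{a,b\in Z}$. The resolvent identity gives
$$(H-z)^{-1}(x,y)=Q(x,y)-\sum_{a,b\in Z}Q(x,a)\,(\mathcal M^{-1})_{ab}\,V_1(b)\,Q(b,y). \tag{18}$$
Also $\mathcal D=\mathcal D_2\det\mathcal M$, where $\mathcal D_2$ is the determinant for $V_2$. All three functions are continuous on $\operatorname{Im}z\ge0$. So $\det\mathcal M(\lambda+i0)\ne0$ on a neighbourhood of $[0,4d]$.

Choose a real $\chi\in C_c^\infty$ supported in this neighbourhood and equal to $1$ on $[0,4d]$. By (17), (18) and Cramer's rule, the functions
$$\chi(\lambda)(H-\lambda-i0)^{-1}(x,y)$$
are bounded in $\mathcal B$ uniformly in $x,y$.

The resolvent kernel is continuous up to the real axis near $\operatorname{supp}\chi$, so the spectrum of $H$ is purely absolutely continuous there. Outside $[0,4d]$ the spectrum is discrete. Hence $\chi(H)=P_{ac}$, and Stone's formula gives
$$e^{-itH}P_{ac}(x,y)=\frac1\pi\int e^{-it\lambda}\chi(\lambda)\operatorname{Im}(H-\lambda-i0)^{-1}(x,y)\,d\lambda .$$
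By Fourier inversion, this is $O(\langle t\rangle^{-d/3})$ uniformly in $x,y$. ∎
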